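# Colon-capturing for extended plus closure without perfectoid rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heitmann and Ma used André's perfectoid theorems to prove that extended plus closure captures colons in complete local domains of mixed characteristic with F-finite residue field. We prove their theorem, including the ramified case and the statements on Tor and local cohomology, using only textbook commutative algebra. The main step is an explicit finite map of complete intersections under which given nilpotent elements become divisible by a root of $p$. The direct summand theorem in mixed characteristic also follows.

## 1. Introduction

Throughout, $(R,\mathfrak m)$ is a complete regular local ring of dimension $d$ and mixed characteristic $(0,p)$, possibly ramified. Its residue field is assumed F-finite, that is, finite over its subfield of $p$-th powers.

For a domain $S$, let $S^+$ be its integral closure in an algebraic closure of its fraction field. An element $z\in S$ lies in Heitmann's *extended plus closure* $\mathfrak a^{epf}$ of an ideal $\mathfrak a$ if there is a nonzero $c\in S$ with $c^\epsilon z\in(\mathfrak a,p^N)S^+$ for all rational $\epsilon>0$ and all $N\ge1$. The choice of $c^\epsilon$ is immaterial, since any two choices differ by a unit.

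**Theorem 1** (Heitmann–Ma [HM]). *Let $R\subseteq S\subseteq R^+$, with $S$ a module-finite $R$-algebra. There is a nonzero $c\in R$ such that the following hold for all rational $\epsilon>0$ and all $N\geq 1$.*

**(a)** *For every ideal $I\subseteq R$ and subset $J\subseteq R$,*
$$c^\epsilon\,(IS:_SJ)\subseteq\big((I:_RJ),\,p^N\big)R^+ .$$
*In particular, $(IS:_SJ)\subseteq((I:_RJ)S)^{epf}$.*

**(b)** *If $y_1,\dots,y_n$ is part of a system of parameters of $S$, then*
$$c^\epsilon\,\big((y_1,\dots,y_{n-1}):_Sy_n\big)\subseteq(y_1,\dots,y_{n-1},p^N)R^+ .$$
*In particular, $((y_1,\dots,y_{n-1}):_Sy_n)\subseteq(y_1,\dots,y_{n-1})^{epf}$.*

**(c)** *For every $R$-module $M$ and $i\ge1$, the element $c^\epsilon$ kills the image of $\operatorname{Tor}_i^R(S,M)$ in $\operatorname{Tor}_i^R(R^+,M)/p^N$.*

**(d)** *If a proper ideal $\mathfrak a\subset S$ contains a power of $p$ and $i<\operatorname{ht}\mathfrak a$, then $c^\epsilon$ kills the image of $H^i_{\mathfrak a}(S)$ in $H^i_{\mathfrak a}(R^+)$.*

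By Cohen's structure theorem, every complete local domain of mixed characteristic with F-finite residue field occurs as such an $S$, and $S^+=R^+$. Also, every Tor or local cohomology class of $R^+$ comes from some such $S$. Thus Theorem 1 contains all four principal theorems of [HM] (Theorems 1.1, 1.2, 1.3 and 1.5).

### Previous proofs

The proof in [HM] uses André's perfectoid Abhyankar lemma [A1], his flatness lemma [A2], almost ring theory, and a Briançon–Skoda theorem in $R^+$. Jiang [J] extended the colon-capturing statement, again by perfectoid methods. Bhatt [B] proved the stronger theorem that the $p$-adic completion of $R^+$ is a big Cohen–Macaulay algebra, using prismatic cohomology and a $p$-adic Riemann–Hilbert functor.

The shortest route to results of this kind that I know is Ma's note [Ma], which credits its idea to André [A3]. It constructs big Cohen–Macaulay algebras without the Abhyankar lemma, but still needs perfectoid rings and the flatness lemma. That lemma has proofs through perfectoid spaces [A2], through prisms [BS, Theorem 7.14], and through the structure theory of perfectoid rings [ČS, §2.3].

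### What is new

The new contribution is Lemma 3 and the proof of Theorem 1 that it gives. Lemma 3 replaces all the perfectoid input. It is proved by writing down $2r+1$ equations and counting dimensions. Iterating it shows that multiplication by $c^\epsilon$, as a map $S\to R^+/p^N$, factors through a finite free $R/p^N$-module (Theorem 4).

Every auxiliary algebra $B$ in the construction is finite and free over $R$. There are no infinite towers, no tilting, no almost ring theory, and no completions of non-Noetherian rings. No form of the flatness lemma or of the homological conjectures is assumed. To my knowledge, this is the first proof of Theorem 1 without perfectoid or prismatic theory. I keep the F-finiteness hypothesis of [HM] and do not reprove Bhatt's stronger theorem.

Several ideas are borrowed. Presenting $S$ as a component of a complete intersection, and taking roots of an element that vanishes on the other components, is the device of [Ma]; I also recall it from Gabber's 2018 MSRI lecture. The divisibility condition in Lemma 3 is that of Roberts's root closure [R]. The lemma is a finite-level counterpart of the Cohen–Macaulayness of perfectoidizations of complete intersections [BM+], and of the ind-syntomic flatness lemma of [ČS], which builds on work of Gabber and Ramero. Its use of a Frobenius lift is in the spirit of the envelope computations in [BS, §2].

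## 2. Covers

We use the following standard facts about Noetherian rings from [Mat].

1. A complete local ring with residue field $\kappa$ of characteristic $p$ is a quotient of some $V[[t_1,\dots,t_n]]$. Here $V$ is a complete discrete valuation ring with uniformizer $p$ and residue field $\kappa$. Every endomorphism of $\kappa$ lifts to $V$ (§29).
2. If $B=A/\mathfrak a$ with $A$ regular local, then $B$ is a complete intersection if and only if $\mathfrak a$ can be generated by $\dim A-\dim B$ elements. This holds for every such presentation. Complete intersections are Cohen–Macaulay (§21).
3. A Cohen–Macaulay local ring that is a module-finite extension of $R$ is free over $R$, by the Auslander–Buchsbaum formula (Theorem 19.1).
4. A module-finite $R$-algebra is a finite product of complete local rings (Theorem 8.15).

**Definition.** A *cover* is a module-finite local $R$-algebra $B$ that is a complete intersection, together with an $R$-algebra map $\theta:B\to R^+$. A *map of covers* is an $R$-algebra map compatible with the maps $\theta$.

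A cover need not be reduced. The existence of $\theta$ forces $R\to B$ to be injective. Hence **every cover has dimension $d$ and is free over $R$**. In particular it has no $p$-torsion. It is also complete, with F-finite residue field.

Let $D$ be any module-finite $R$-algebra with an $R$-algebra map to $R^+$. Since $R^+$ is a domain, this map factors through exactly one local factor of $D$. Call that factor $D^\circ$. As above, $\dim D^\circ=d$.

**Lemma 2.** *Suppose that, as a ring, $D=A[T_1,\dots,T_s]/(E_1,\dots,E_\ell)$, where $A$ is regular local, $D$ is module-finite over $A$, and $\dim A+s-\ell=d$. Then $D^\circ$ is a cover.*

*Proof.* We have $D^\circ=A[T]_{\mathfrak N}/(E_1,\dots,E_\ell)$ for a maximal ideal $\mathfrak N$ of $A[T]$. Since $D$ is finite over $A$, the ideal $\mathfrak N$ lies over the maximal ideal of $A$. So $A[T]_{\mathfrak N}$ is regular of dimension $\dim A+s=d+\ell$. Apply fact 2. ∎

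In particular we can *adjoin roots*. Let $B$ be a cover, $P\in B[T]$ a monic polynomial, and $x\in R^+$ a root of $\theta(P)$. Then $(B[T]/(P))^\circ$, with $T\mapsto x$, is a cover, because we have added one variable and one equation to a presentation of $B$.

## 3. The construction

**Lemma 3.** *Let $q>1$ be a power of $p$, and let $B$ be a cover containing an element $\pi$ with $\pi^q=p$. There is a map of covers $B\to B'$ that sends every $w\in B$ with $w^q\in pB$ into $\pi B'$.*

*Proof.* Write
$$B=A/(f_1,\dots,f_r),\qquad A=V[[t_1,\dots,t_n]],\qquad \dim A=d+r.$$
Lift the $q$-th power map of $\kappa=V/pV$ to $V$, and extend it to $\varphi:A\to A$ by $t_j\mapsto t_j^q$. Then $\varphi$ is injective, and
$$\varphi(a)\equiv a^q \pmod{pA}\qquad\text{for all }a\in A. \tag{1}$$
Because $\kappa$ is F-finite, $A/(p,t_1^q,\dots,t_n^q)$ has finite dimension over $\kappa^q$. By completeness, $A$ is therefore module-finite over $\varphi(A)$ [Mat, Theorem 8.4].

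Using (1), write $\varphi(f_i)=f_i^q-ph_i$ with $h_i\in A$, and set
$$D=\frac{A[Y,Z_1,\dots,Z_r]}{\big(\,Y^q-p,\quad f_i-YZ_i,\quad Z_i^q-h_i\quad(1\le i\le r)\,\big)}.$$

*Step 1: a finite map $B\to D$.* In $D$ we have
$$\varphi(f_i)=f_i^q-ph_i=Y^qZ_i^q-ph_i=0 .$$
So there is a ring map
$$\iota:B\to D,\qquad \bar a\mapsto\varphi(a).$$
The monic equations for $Y$ and the $Z_i$ make $D$ finite over $A$, and $A$ is finite over $\varphi(A)$. Hence $\iota$ is finite. We make $D$ an $R$-algebra **through $\iota$**.

*Step 2: a compatible map $D\to R^+$.* The homomorphism $\varphi(A)\to R^+$ given by $\varphi(a)\mapsto\theta(\bar a)$ extends to a homomorphism $\psi:A\to R^+$. To see this, choose a prime $\mathfrak P$ of $A$ lying over its kernel. The map extends to an embedding of $A/\mathfrak P$ in the algebraically closed field $\operatorname{Frac}R^+$, and the image lies in $R^+$ by integrality.

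Since $\psi(\varphi(f_i))=0$, we have $\psi(f_i)^q=p\,\psi(h_i)$. Thus $z_i=\psi(f_i)/\theta(\pi)$ satisfies $z_i^q=\psi(h_i)$, and so $z_i\in R^+$. Sending $Y\mapsto\theta(\pi)$ and $Z_i\mapsto z_i$ extends $\psi$ to a map $D\to R^+$ whose composite with $\iota$ is $\theta$.

*Step 3: counting.* The presentation of $D$ has $r+1$ variables and $2r+1$ equations over $A$, and
$$(d+r)+(r+1)-(2r+1)=d .$$
By Lemma 2, $B'=D^\circ$ is a cover, and $\iota$ induces a map of covers $B\to B'$.

*Step 4: divisibility.* Suppose $w^q\in pB$, and lift $w$ to $a\in A$. Then $a^q\in(p,f_1,\dots,f_r)A$. By (1), also $\varphi(a)\in(p,f_1,\dots,f_r)A$. All these generators are divisible by $Y$ in $D$, so $\iota(w)\in YD$.

In particular $\pi=uY$ in $B'$ for some $u$. Taking $q$-th powers gives $p=u^qp$, so $u^q=1$. Hence $YB'=\pi B'$, which proves the lemma. ∎

**Theorem 4.** *Let $S$ be as in Theorem 1. There are a nonzero $c\in R$ and a cover $C$ with $\theta(C)=S$ such that the following holds, where $Q=\ker(C\to S)$. For every rational $\epsilon>0$ and every $N\geq1$, there are a map of covers $C\to B$ and an element $\gamma\in B$ with*
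$$\theta(\gamma)=c^\epsilon\qquad\text{and}\qquad\gamma Q\subseteq p^NB .$$

*Proof.* Start with the cover $R$, and successively adjoin algebra generators of $S$ as roots of monic polynomials. This gives a cover $C$ with $\theta(C)=S$.

Since $\dim C/Q=d=\dim C$, the prime $Q$ is minimal. Choose $g\in C\setminus Q$ lying in all the other minimal primes of $C$. Then every element of $gQ$ is nilpotent. The nonzero element $\theta(g)\in S$ is integral over $R$, so it has a nonzero multiple in $R$. Replacing $g$ by a multiple, we may assume $c:=\theta(g)\in R\setminus\{0\}$.

Now fix $N$ and $\epsilon=a/m$, with $a,m$ positive integers. Adjoin a root $\gamma$ of $T^m-g^a$, with $\theta(\gamma)=c^\epsilon$. Let $u_1,\dots,u_s$ generate $Q$. Each $w_i=\gamma u_i$ is nilpotent, because $w_i^m=g^au_i^m$. Choose a power $q>1$ of $p$ with $w_i^q=0$ for all $i$, and adjoin a root $\pi$ of $T^q-p$.

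By Lemma 3, in a further cover we have $w_i=\pi w_i'$ for all $i$. Then $p(w_i')^q=w_i^q=0$. Covers have no $p$-torsion, so $(w_i')^q=0$. We can therefore apply Lemma 3 again to the $w_i'$, with the same $q$ and $\pi$. After $qN$ applications we reach a cover $B$ in which every $\gamma u_i$ is divisible by $\pi^{qN}=p^N$. ∎

Write $\tilde z\in C$ for a lift of $z\in S$. Theorem 4 gives well-defined $C$-linear maps
$$S/p^NS\xrightarrow{\ z\,\mapsto\,\gamma\tilde z\ }B/p^NB\xrightarrow{\ \theta\ }R^+/p^NR^+ \tag{2}$$
whose composite is $z\mapsto c^\epsilon z$.

## 4. Proof of Theorem 1

Take $c$, $C$ and $Q$ from Theorem 4, and fix $\epsilon$ and $N$. In each of (a), (b) and (c), we first choose an integer $k$ that does not depend on $B$. We then take $B$ and $\gamma$ from Theorem 4 with $N+k$ in place of $N$.

**(a)** Generators $j_1,\dots,j_s$ of the ideal $JR$ define an injection $R/(I:J)\to(R/I)^s$, $x\mapsto(xj_1,\dots,xj_s)$. The Artin–Rees lemma for this injection gives $k$ with
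$$\big((I,p^{N+k}):_RJ\big)\subseteq\big((I:_RJ),\,p^N\big). \tag{3}$$
If $z\in(IS:_SJ)$, then $J\tilde z\subseteq IC+Q$. Hence $J\gamma\tilde z\subseteq(I,p^{N+k})B$. Applying (3) to each coordinate of $\gamma\tilde z$ in an $R$-basis of $B$, we get
$$\gamma\tilde z\in\big((I:_RJ),\,p^N\big)B.$$
Now apply $\theta$.

**(b)** First lift $y_1,\dots,y_n$ to part of a system of parameters $\tilde y_1,\dots,\tilde y_n$ of $C$, as follows. Suppose $\tilde y_1,\dots,\tilde y_{i-1}$ have been chosen, and let $y'$ be any lift of $y_i$. Finitely many primes $P\supseteq(\tilde y_1,\dots,\tilde y_{i-1})$ have $\dim C/P=d-i+1$. None contains $y'C+Q$, because $\dim S/(y_1,\dots,y_i)=d-i$. By the coset form of prime avoidance [K, Theorem 124], some $\tilde y_i\in y'+Q$ lies in none of them.

Put $\mathfrak y=(\tilde y_1,\dots,\tilde y_n)C$. Then $\dim R/(\mathfrak y\cap R)=\dim C/\mathfrak y=d-n$, so $\mathfrak y\cap R$ contains an $R$-regular sequence $\mathbf x=x_1,\dots,x_n$. Choose $k$ such that $p^k$ kills the $p$-power torsion of $R/(\mathbf x)$.

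The ring $B$ is Cohen–Macaulay of dimension $d$ and finite over $C$. Hence both $\tilde y_1,\dots,\tilde y_n$ and $\mathbf x$ are $B$-regular sequences. The Koszul resolution and Rees's lemma [BH, Lemma 1.2.4] give, respectively, the two isomorphisms in
$$B/\mathfrak yB\;\cong\;\operatorname{Ext}^n_B(B/\mathfrak yB,B)\;\cong\;\operatorname{Hom}_B(B/\mathfrak yB,\,B/\mathbf xB)\;\subseteq\;B/\mathbf xB .$$
The last module is free over $R/(\mathbf x)$. So $p^k$ kills the $p$-power torsion of $B/\mathfrak yB$.

Now suppose $zy_n\in(y_1,\dots,y_{n-1})S$. Write $\equiv$ for congruence modulo $(\tilde y_1,\dots,\tilde y_{n-1})B$. Since $\gamma Q\subseteq p^{N+k}B$, we have
$$\gamma\tilde z\,\tilde y_n\equiv p^{N+k}w$$
for some $w\in B$. Then $p^{N+k}w\in\mathfrak yB$, and hence $p^kw\in\mathfrak yB$. Write $p^kw\equiv b\tilde y_n$. This gives $(\gamma\tilde z-p^Nb)\tilde y_n\equiv0$, and regularity gives $\gamma\tilde z\equiv p^Nb$. Now apply $\theta$.

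**(c)** Tor commutes with direct limits and $c$ does not depend on $M$, so we may assume $M$ is finitely generated. Choose $k$ such that $p^k$ kills the $p$-power torsion of $M$. Then the natural map
$$\operatorname{Tor}^R_i(R/p^{N+k},M)\to\operatorname{Tor}^R_i(R/p^N,M)$$
is zero for $i\geq1$. Indeed, both modules vanish for $i\ge2$, and for $i=1$ the map is multiplication by $p^k$ from $(0:_Mp^{N+k})$ to $(0:_Mp^N)$.

Since $B$ is free, $B/p^{N+k}\to B/p^N$ also induces zero on $\operatorname{Tor}_i^R(-,M)$. By (2), the map $c^\epsilon:S\to R^+/p^N$ factors through this one, so it too induces zero. The claim follows from the exact sequence
$$\operatorname{Tor}_i^R(R^+,M)\xrightarrow{\,p^N\,}\operatorname{Tor}_i^R(R^+,M)\to\operatorname{Tor}_i^R(R^+/p^N,M).$$

**(d)** Let $\ell=\operatorname{ht}\mathfrak a$ and $\eta\in H^i_{\mathfrak a}(S)$, with $i<\ell$. The assertion does not involve $N$, so choose $N$ with $p^N\in\mathfrak a$ and $p^N\eta=0$, and take $B$ for this $N$. Then $\eta=\partial\xi$ for some $\xi\in H^{i-1}_{\mathfrak a}(S/p^N)$, where $\partial$ is the connecting map for multiplication by $p^N$.

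Since $\dim R/(\mathfrak a\cap R)=\dim S/\mathfrak a\le d-\ell$, the ideal $\mathfrak a\cap R$ contains an $R$-regular sequence $p^N,x_2,\dots,x_\ell$. Let $\mathfrak b\subset C$ be the preimage of $\mathfrak a$. It contains the $B/p^N$-regular sequence $x_2,\dots,x_\ell$, so $H^{i-1}_{\mathfrak b}(B/p^N)=0$.

Applying $H^{i-1}_{\mathfrak b}$ to (2) shows that $c^\epsilon$ kills the image of $\xi$ in $H_{\mathfrak a}^{i-1}(R^+/p^N)$. By naturality of $\partial$, it kills the image of $\eta$ in $H^i_{\mathfrak a}(R^+)$. ∎

## 5. Consequences for regular rings

Theorem 4 also gives direct proofs of two consequences discussed in [HM].

**Corollary 5** (André [A2]; Heitmann–Ma [HM]). *Let $R_0$ be any regular local ring of mixed characteristic. Then $R_0$ is a direct summand of each of its module-finite extension rings, and $I^{epf}=I$ for every ideal $I\subseteq R_0$.*

*Proof.* Choose a faithfully flat local extension $R_0\to R$, with $R$ complete regular and with perfect residue field. Extend the $\mathfrak m$-adic order valuation of $R$ to a $\mathbb Q$-valued valuation $v$ of $\operatorname{Frac}R^+$. Then $v\geq1$ on $\mathfrak mR^+$.

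*Claim. If $S$ is as in Theorem 1 and $u\in S$ has $v(u)<1$, then some $R$-linear map $S\to R$ sends $u$ to a unit.*

Choose $\epsilon$ with $v(c^\epsilon u)<1$. For any $N$, the element $\gamma\tilde u$ given by Theorem 4 lies outside $\mathfrak mB$, so one of its coordinates in an $R$-basis of $B$ is a unit. By (2), we obtain an $R$-linear map $\lambda_N:S\to R/p^N$ sending $u$ to a unit.

Let $\tau:R^b\to R^a$ be the transpose of a presentation matrix of $S$. Then $\lambda_N$ is represented by a vector $e\in R^b$ with $\tau(e)\in p^NR^a$. For large $N$, Artin–Rees gives $\tau(e)=p\tau(e')$ for some $e'$. The vector $e-pe'$ defines a map $S\to R$ that agrees with $\lambda_N$ modulo $p$. This proves the claim.

If $R_0\subseteq S_0$ is module-finite, then by lying over, $S_0\otimes_{R_0}R$ has a domain quotient $S\supseteq R$. The claim with $u=1$ splits $R\to S$, and hence $R\to S_0\otimes_{R_0}R$. By faithful flatness, $R_0\to S_0$ splits.

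Finally, let $x\in I^{epf}$, with multiplier $c_0\neq0$. Choose a rational $\delta>0$ such that $u=c_0^\delta$ has $v(u)<1$. For each $N$, we have $ux\in(I,p^N)S$ for some module-finite $R$-algebra $S\subseteq R^+$ containing $u$. The claim gives $x\in(I,p^N)R$. By Krull's intersection theorem and faithful flatness, $x\in IR\cap R_0=I$. ∎

## References

[A1] Y. André, *Le lemme d'Abhyankar perfectoïde*, Publ. Math. IHÉS 127 (2018), 1–70.

[A2] Y. André, *La conjecture du facteur direct*, Publ. Math. IHÉS 127 (2018), 71–93.

[A3] Y. André, *Weak functoriality of Cohen–Macaulay algebras*, J. Amer. Math. Soc. 33 (2020); arXiv:1801.10010.

[B] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.

[BH] W. Bruns and J. Herzog, *Cohen–Macaulay Rings*, Cambridge University Press, 1993.

[BM+] B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, *Perfectoid pure singularities*, arXiv:2409.17965.

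[BS] B. Bhatt and P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022), 1135–1275.

[ČS] K. Česnavičius and P. Scholze, *Purity for flat cohomology*, Ann. of Math. 199 (2024); arXiv:1912.10932.

[HM] R. Heitmann and L. Ma, *Extended plus closure in complete local rings*, J. Algebra 571 (2021); arXiv:1708.05761.

[J] Z. Jiang, *Closure operations in complete local rings of mixed characteristic*, arXiv:2010.12564.

[K] I. Kaplansky, *Commutative Rings*, revised edition, University of Chicago Press, 1974.

[Ma] L. Ma, *A short proof of the direct summand theorem via the flatness lemma*, https://www.math.purdue.edu/~ma326/DSC.pdf.

[Mat] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1989.

[R] P. Roberts, *The root closure of a ring of mixed characteristic*, preprint, 2008.
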